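\documentclass{amsart}
\usepackage{amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\Sym}{\mathrm{Sym}}
\DeclareMathOperator{\divv}{div}

\title[Almost sure conditional stability]{Almost sure conditional stability of Unique Continuation and Cauchy problems with rough random coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

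\begin{abstract}
Error bounds for numerical solutions of unique continuation and Cauchy problems rest on conditional stability. For $\divv(a\nabla u)=0$ with matrix-valued $a$ in three or more dimensions, this requires essentially log-Lipschitz coefficients, and for H\"older continuous $a$ even uniqueness can fail. We show that such failure is exceptional. Let $a=\exp(\sigma X)$, where $X$ is a random field of symmetric matrices that is H\"older continuous with \emph{any} positive exponent and has a non-degenerate Gaussian component, and $\sigma$ is a random amplitude. Then unique continuation holds almost surely, with a modulus of stability $\exp(-|\log\delta|^\gamma)$ for every $\gamma<1$. At each noise level $\delta$, H\"older stability holds with probability arbitrarily close to one, with constants independent of $\delta$. For Mat\'ern fields in three dimensions, the almost sure results hold for every fixed amplitude. Algebraic error bounds for regularized least squares approximations follow. The proof uses neither Carleman estimates nor a frequency function.
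\end{abstract}
\maketitle

\section{Introduction}

\subsection{UC and Cauchy problems}
Let $\Omega\subset\R^n$, $n\ge2$, be a bounded domain, and let $a$ be a bounded, uniformly positive definite field of symmetric matrices. We are concerned with recovering a solution of $-\divv(a\nabla u)=\ell$ in $\Omega$ from incomplete information. In the Unique Continuation (UC) problem, $u$ is given on a subdomain $\omega\Subset\Omega$. In the Cauchy problem, $u$ and its conormal derivative are given on a part $\Sigma$ of $\partial\Omega$.

Neither problem depends continuously on its data. Call $w$ a \emph{solution} if $\divv(a\nabla w)=0$ weakly. For domains $\emptyset\ne\omega\subset G\Subset\Omega$, the accuracy on $G$ that can be reached at noise level $\delta$ is governed by
\[
\Phi_a(\delta):=\sup\big\{\|w\|_{L_2(G)}\colon w\text{ a solution in }\Omega,\ \|w\|_{L_2(\Omega)}\le1,\ \|w\|_{L_2(\omega)}\le\delta\big\}.
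\]
The classical \emph{propagation of smallness} estimate says that
\begin{equation}\label{eq:holder}
\Phi_a(\delta)\lesssim\delta^\alpha\quad\text{for some }\alpha>0.
\end{equation}
Here $f\lesssim g$ means that $f\le Cg$ for a constant $C$ that does not depend on the parameters that are being varied, and $f\eqsim g$ means $f\lesssim g\lesssim f$.

Monsuur and Stevenson \cite{MS} start from \eqref{eq:holder} for the Laplacian. They deduce conditional stability of both problems in ultra-weak form, and from that error bounds for least squares discretizations. The same estimate underlies the framework of \cite{DMS} and the stabilized methods of \cite{BNO}. The range of coefficients covered by all these methods is therefore limited by the range in which $\Phi_a$ can be bounded.

\subsection{Rough coefficients}
In the plane, unique continuation needs no regularity of $a$ \cite{Al}. For $n\ge3$ it holds for Lipschitz $a$ \cite{AKS,GL}, and so does \eqref{eq:holder}, see \cite{ARRV}. Jeznach \cite{Je} extended unique continuation to moduli of continuity $\mathfrak m$ with $\int_0 dt/\mathfrak m(t)=\infty$, under mild side conditions. This is where the deterministic theory ends. After the examples of Pli\'s \cite{Pl} and Miller \cite{Mi}, Mandache \cite{Ma} constructed, whenever the integral converges, a coefficient with modulus $\mathfrak m$ and a nonzero solution that vanishes on an open set. In particular, no H\"older exponent below one is sufficient. For scalar coefficients the exponent $\frac12$ suffices \cite{Half}, see also \cite{Je}, but that result relies on isotropy.

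The lognormal fields that are used to model heterogeneous media are often only H\"older continuous, with a small exponent \cite{CST}. For anisotropic media of this kind, the results above do not even say whether the UC and Cauchy problems determine their solutions.

\subsection{Random coefficients}
We prove that they do, and nearly as stably as for the Laplacian. Let $a=\exp(\sigma X)$ as in Assumption~\ref{ass} below, with $X$ H\"older continuous of an arbitrary order $\beta>0$. Theorem~\ref{thm:main} states that, for every $p>0$, there are $\alpha,C>0$ with
\[
\PP\big(\Phi_a(\delta)\le C\delta^\alpha\big)\ge1-p\quad\text{for all }\delta\in(0,1],
\]
and that almost surely $\Phi_a(\delta)\lesssim\exp(-|\log\delta|^\gamma)$ for all $\gamma<1$. Each of these bounds holds for \emph{all} solutions at once, including those chosen with knowledge of the realization.

The field $X$ may be the sum of an arbitrary H\"older field, for instance the logarithm of one of the counterexamples, and a small Gaussian field of class $C^k$. In this sense the coefficients of Pli\'s, Miller and Mandache form a null set. To our knowledge, this is the first unique continuation theorem for matrix-valued coefficients that are merely H\"older continuous and have no special structure.

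\subsection{Three balls estimates by counting}
The proof has two stages. First, a comparison of volumes shows that a three balls estimate holds on a subspace of solutions whose codimension is a small fraction of the number of relevant spherical harmonics. This leaves few candidates for a violation of the estimate. Second, a tiny random change of $a$, near the point where a candidate peaks, subjects that candidate to many independent linear conditions. A union bound then removes all candidates. The second stage requires that two solutions cannot live on disjoint sets. This is itself a unique continuation property, and we obtain it by induction over scales.

Several ingredients have precedents. Volumes of spaces of solutions are compared across shells in \cite{CM,LW}. Subharmonicity gives lower bounds for randomly perturbed determinants in \cite{HS}. Nets combined with small ball probabilities bound the least singular value of tall random matrices in \cite{RV}. Passing to smaller balls on which a solution grows more slowly is a device of \cite{LM}. The closest results in spirit are the probabilistic unique continuation estimate on the lattice $\mathbb Z^2$ in \cite{DS}, and the estimates for rough periodic coefficients in \cite{AKuS}. Both concern scales above a fixed microscopic one, whereas the counterexamples live at arbitrarily small scales.

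\subsection{Organization}
Sect.~\ref{sec:2} states the main theorem and derives conditional stability of both problems. Sect.~\ref{sec:3} gives the consequence for least squares approximations. The main theorem is proved in Sect.~\ref{sec:4}--\ref{sec:7}. Sect.~\ref{sec:4} contains the first stage, Sect.~\ref{sec:5} the overlap property, Sect.~\ref{sec:6} the second stage, and Sect.~\ref{sec:7} the passage from balls to domains. Sect.~\ref{sec:8} lists what remains open.

\section{Conditional stability}\label{sec:2}
Let $D\Supset\Omega$ be an open ball, and let $\Sym$ be the space of real symmetric $n\times n$ matrices with the Frobenius inner product.

\begin{assumption}\label{ass}
The coefficient is $a=\exp(\sigma X)$ with $X=X_0+X_1$, where $\sigma$, $X_0$, $X_1$ are independent and the following holds.
\begin{enumerate}
\item The random variable $\sigma>0$ has a density $f_\sigma$.
\item For some $\beta\in(0,1)$, almost surely $X_0,X_1\in C^\beta(\overline D;\Sym)$.
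\item The field $X_1$ is centered Gaussian. For some $\kappa>0$, every $\psi\in C_c^\infty(D;\Sym)$ lies in its Cameron--Martin space, with norm $\lesssim\|\psi\|_{H^\kappa(\R^n)}$.
\end{enumerate}
\end{assumption}

The law of $X_0$ is arbitrary. Condition (3) holds if the components of $X_1$ in a basis of $\Sym$ are independent stationary fields with spectral densities $\gtrsim(1+|\xi|^2)^{-\kappa}$. Mat\'ern fields of any smoothness $\nu>0$ qualify, with $\kappa=\nu+n/2$ and $\beta<\min(\nu,1)$.

\begin{theorem}[Propagation of smallness]\label{thm:main}
Let Assumption~\ref{ass} hold.
\begin{enumerate}
\item[(i)] For domains $\emptyset\ne\omega\subset G\Subset\Omega\Subset D$ and $p\in(0,1)$, there are $\alpha,C>0$ such that
\[
\PP\big(\Phi_a(\delta)\le C\delta^\alpha\big)\ge1-p\quad(\delta\in(0,1]).
\]
\item[(ii)] Almost surely, for all such domains and all $\gamma<1$, there is a $C<\infty$ such that
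\[
\Phi_a(\delta)\le C\exp(-|\log\delta|^\gamma)\quad(\delta\in(0,1]).
\]
\end{enumerate}
In particular, almost surely every solution in a subdomain of $D$ that vanishes on a nonempty open set vanishes identically.
\end{theorem}

By Fubini's theorem, (ii) also holds for Lebesgue almost every deterministic $\sigma$. In an important case there are no exceptional amplitudes.

\begin{corollary}[Mat\'ern fields]\label{cor:matern}
Let the components of $X$ be independent centered Mat\'ern fields on $\R^3$ with unit variance, smoothness $\nu>0$ and correlation length $\lambda>0$. Then for every fixed $\sigma>0$, statement \emph{(ii)} holds for $a=\exp(\sigma X)$, simultaneously for all bounded domains.
\end{corollary}

\begin{proof}
Let $\pi(\sigma,\lambda)$ be the probability of this statement. By Theorem~\ref{thm:main} for an increasing sequence of balls, $\pi(\sigma,1)=1$ for almost every $\sigma$. The statement is invariant under dilations, so $\pi$ does not depend on $\lambda$. By \cite[Thm.~2]{Zh}, in dimension at most three, two centered Mat\'ern fields with the same $\nu$ and the same value of $\sigma^2\lambda^{-2\nu}$ have equivalent laws on bounded sets. So $\pi(\sigma,\lambda)=1$ whenever $\pi(\sigma\lambda^{-\nu},1)=1$, and given $\sigma$ this is true for some $\lambda$.
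\end{proof}

\subsection{Conditional stability for the UC problem}
Since $a$ is not differentiable, test functions from $H^2_0(\Omega)$ as in \cite{MS} are not available, and we use the standard weak form. Put $(Bz)(v):=\int_\Omega a\nabla z\cdot\nabla v\,dx$. The next two results are deterministic and follow the arguments of \cite{ARRV,MS}. Their constants depend only on the geometry and on the ellipticity bounds of $a$, so Theorem~\ref{thm:main} can be inserted directly.

\begin{corollary}[Conditional stability UC]\label{cor:UC}
If $z\in H^1(\Omega)$ satisfies $\|z\|_{L_2(\Omega)}\le1$ and $\|Bz\|_{H^{-1}(\Omega)}+\|z\|_{L_2(\omega)}\le\delta\le1$, then $\|z\|_{L_2(G)}\lesssim\delta+\Phi_a(\delta)$.
\end{corollary}

\begin{proof}
Let $\widehat z\in H^1_0(\Omega)$ solve $B\widehat z=Bz$, so that $\|\widehat z\|_{H^1(\Omega)}\lesssim\delta$. Then $z-\widehat z$ is a solution, with $L_2$-norm $\lesssim1$ on $\Omega$ and $\lesssim\delta$ on $\omega$.
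\end{proof}

\subsection{Conditional stability for the Cauchy problem}
Let $\Omega$ be Lipschitz, let $\Sigma\ne\emptyset$ be open in $\partial\Omega$, and let $G\subset\Omega$ have positive distance to $\partial\Omega\setminus\Sigma$. Let $V$ be the closure in $H^1(\Omega)$ of the smooth functions that vanish near $\partial\Omega\setminus\Sigma$. The space $H^{1/2}(\Sigma)$ carries the quotient norm of $H^1(\Omega)$.

\begin{corollary}[Conditional stability Cauchy]\label{cor:Cauchy}
There are domains $\widetilde\omega\subset\widetilde G\Subset\widetilde\Omega\Subset D$, independent of $a$, whose modulus $\widetilde\Phi_a$ has the following property. If $\|z\|_{L_2(\Omega)}\le1$ and $\|Bz\|_{V'}+\|z\|_{H^{1/2}(\Sigma)}\le\delta\le1$, then $\|z\|_{L_2(G)}\lesssim\delta+\widetilde\Phi_a(\delta)$.
\end{corollary}

\begin{proof}
Let $U\Subset D$ be a nonempty finite union of balls centered on $\Sigma$ that covers $\overline G\cap\partial\Omega$ and whose closure avoids $\partial\Omega\setminus\Sigma$. Take $\widetilde\Omega:=\Omega\cup U$, a ball $\widetilde\omega\Subset U\setminus\overline\Omega$, and a domain $\widetilde G\Subset\widetilde\Omega$ containing $G\cup\widetilde\omega$. Choose $z_0$ with $z_0=z$ on $\Sigma$ and $\|z_0\|_{H^1(\Omega)}\le\delta$. The zero extension of $z-z_0$ lies in $H^1(\widetilde\Omega)$ and vanishes on $\widetilde\omega$. Its residual in $H^{-1}(\widetilde\Omega)$ is $\lesssim\delta$, because functions in $C_c^\infty(\widetilde\Omega)$ restrict to $V$. Apply Corollary~\ref{cor:UC}.
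\end{proof}

\section{Least squares approximations}\label{sec:3}
We illustrate the numerical consequences for the UC problem, using the regularized least squares approach of \cite{DMS} in first order form. Let $Z\subset H^1(\Omega)\times H(\divv;\Omega)$ be finite dimensional. Given $(\ell,q)\in L_2(\Omega)\times L_2(\omega)$ and $\eps>0$, let $(u_\eps,\tau_\eps)$ minimize
\[
\|\tau-a\nabla z\|_{L_2(\Omega)}^2+\|\divv\tau+\ell\|_{L_2(\Omega)}^2+\|z-q\|_{L_2(\omega)}^2+\eps^2\|z\|_{L_2(\Omega)}^2
\]
over $(z,\tau)\in Z$. For $u\in H^1(\Omega)$ with $a\nabla u\in H(\divv;\Omega)$, set
\begin{align*}
\cE_{\rm data}&:=\|\divv(a\nabla u)+\ell\|_{L_2(\Omega)}+\|u-q\|_{L_2(\omega)},\\
\cE_{\rm appr}&:=\min_{(z,\tau)\in Z}\|u-z\|_{H^1(\Omega)}+\|a\nabla u-\tau\|_{H(\divv;\Omega)}.
\end{align*}

\begin{corollary}
Let Assumption~\ref{ass} hold and let $p\in(0,1)$. There are $\alpha,C>0$ such that for each $\eps\in(0,1]$, with probability at least $1-p$,
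\[
\|u-u_\eps\|_{L_2(G)}\le C\eps^\alpha
\]
for all $Z$, $u$, $\ell$, $q$ with $\|u\|_{L_2(\Omega)}\le1$ and $\cE_{\rm data}+\cE_{\rm appr}\le\eps$.
\end{corollary}

\begin{proof}
Outside an event of probability $p/2$, the ellipticity bounds of $a$ are below a fixed number. The functional is then $\lesssim\eps^2$ at a best approximation, hence also at the minimizer. So $e:=u-u_\eps$ satisfies $\|e\|_{L_2(\Omega)}\lesssim1$ and $\|e\|_{L_2(\omega)}\lesssim\eps$. For $v\in H^1_0(\Omega)$,
\[
(Be)(v)=\int_\Omega(\tau_\eps-a\nabla u_\eps)\cdot\nabla v+\divv(\tau_\eps-a\nabla u)\,v\,dx\lesssim\eps\|v\|_{H^1(\Omega)}.
\]
Apply Corollary~\ref{cor:UC}, and Theorem~\ref{thm:main}(i) with $p/2$.
\end{proof}

\section{A three balls estimate up to a small codimension}\label{sec:4}

\subsection{Conventions}
For an open set $U$ we write
\[
|u|_U:=\|\nabla u\|_{L_2(U)},\qquad[u]_U:=\sup_U|\nabla u|,
\]
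and $B_\rho:=B(0,\rho)$. Spaces of solutions consist of $H^1$-functions modulo constants. Fix $\Omega\Subset D$ and $H\ge2$, and let
\[
\cE_H:=\big\{\|X\|_{C^\beta(\overline D)}\le H,\ H^{-1}\le\sigma\le H,\ f_\sigma(\sigma)\le H\big\}.
\]
Then $\PP(\cE_H)\to1$ as $H\to\infty$. Constants may depend on $n$, $H$, $\Omega$, $D$ and the constants in Assumption~\ref{ass}. On $\cE_H$, the Caccioppoli inequality and the interior $C^{1,\beta}$-estimate \cite[Sect.~8.11]{GT} hold with uniform constants, also after rescaling a small ball to unit size. All events below are universally measurable, being built from projections of Borel sets.

We use the Gaussian part of $X$ only as follows. Let $\psi_1,\dots,\psi_d\in C_c^\infty(D;\Sym)$, with $\sum_\nu\|\psi_\nu\|_{H^\kappa}^2$ below a suitable constant. Then, after enlarging the probability space,
\begin{equation}\label{eq:split}
X=\widetilde X+\sum_\nu\xi_\nu\psi_\nu,
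\end{equation}
where the $\xi_\nu$ are independent standard normal variables, independent of $(\sigma,\widetilde X)$. Indeed, equip $\mathrm{span}\{\psi_\nu\}$ with the Cameron--Martin inner product. The component of $X_1$ in this space is standard normal and independent of the remainder. The covariance of $\sum_\nu\xi_\nu\psi_\nu$ has trace at most one, so it is dominated by the identity and can be split off.

\subsection{Volumes}
In this subsection $a$ is a real or complex matrix field on $B_1$ with $\|a-I\|_{L_\infty}\le\eps\le\frac12$. Let $\cH_\rho$ be the Hilbert space of harmonic functions on $B_\rho$ modulo constants, with norm $|\cdot|_{B_\rho}$. For $\rho'<\rho\le1$ define $T_{\rho',\rho}\colon\cH_\rho\to\cH_{\rho'}$ as follows. Given $h$, let $u$ be the solution in $B_\rho$ with the boundary values of $h$, and let $T_{\rho',\rho}h$ be the harmonic function with the values of $u$ on $\partial B_{\rho'}$. These operators are compact, and
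\[
T_{\rho'',\rho'}T_{\rho',\rho}=T_{\rho'',\rho},\qquad\|T_{\rho',\rho}h\|\eqsim|u|_{B_{\rho'}},\qquad\|h\|\eqsim|u|_{B_\rho}.
\]
For singular values $s_1\ge s_2\ge\cdots$ put $V_k(T):=s_1(T)\cdots s_k(T)$. We use Horn's inequality $V_k(ST)\le V_k(S)V_k(T)$.

For $a=I$, the operator $T_{\rho',\rho}$ is diagonal in the solid spherical harmonics, with singular values $(\rho'/\rho)^{\lambda_j}$. Here $(\lambda_j)$ lists the numbers $l+\frac n2-1$, $l\ge1$, with multiplicity, so that $\lambda_j\eqsim j^{1/(n-1)}$. Put $\Theta_k:=\lambda_1+\dots+\lambda_k$.

\begin{lemma}\label{lem:upper}
For $t:=\log(\rho/\rho')\ge\log2$ and $k\le2N$,
\[
V_k(T_{\rho',\rho})\le\exp(-t\Theta_k+C\eps tN\lambda_N).
\]
\end{lemma}

\begin{proof}
Testing with $u-h$ gives $|u-h|_{B_\rho}\le2\eps|h|_{B_\rho}$. Harmonic replacement does not increase the energy, so $T_{\rho',\rho}$ is within $2\eps$ in norm of the operator for $a=I$. Hence, for any $t>0$, its $j$-th singular value is at most $e^{-t\lambda_j}+2\eps$. If $t\le1/\lambda_{2N}$ and $j\le2N$, this is at most $e^{-t\lambda_j}(1+2e\eps)$. In general, factor $T_{\rho',\rho}$ into $\lceil t\lambda_{2N}\rceil\lesssim t\lambda_N$ such operators and apply Horn's inequality.
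\end{proof}

When this upper bound is nearly attained, most solutions behave like harmonic functions.

\begin{lemma}\label{lem:codim}
Let $a$ be real, $\eta\le\frac14$, $t:=\log(1/\eta)$ and $\theta\ge\eps$, with $\theta t$ sufficiently small. Suppose that
\begin{equation}\label{eq:lower}
V_N(T_{\eta,1})\ge\exp(-t\Theta_N-\theta tN\lambda_N).
\end{equation}
Then the space of solutions in $B_1$ contains
\begin{enumerate}
\item[(a)] a subspace of codimension $\lesssim\theta tN$ on which
\[
|u|_{B_{1/2}}\lesssim2^{-\lambda_N/2}|u|_{B_1}+\eta^{-2\lambda_N}|u|_{B_\eta};
\]
\item[(b)] a subspace of dimension at least $N/2$ on which $|v|_{B_\eta}\gtrsim\eta^{2\lambda_N}|v|_{B_1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\lambda:=\lambda_N$ and $T:=T_{\eta,1}=T_2T_1$, with $T_1:=T_{1/2,1}$ and $T_2:=T_{\eta,1/2}$. Put $t_1:=\log2$ and $t_2:=t-t_1$. Let $U$ be spanned by the first $N$ right singular vectors of $T$, and let $P$ be the orthogonal projector onto $TU$.

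Suppose that $k$ of the first $N$ singular values of $T$ are below $e^{-2t\lambda}$. Then $V_N(T)\le V_{N-k}(T)e^{-2t\lambda k}$. Lemma~\ref{lem:upper}, \eqref{eq:lower} and $\Theta_N-\Theta_{N-k}\le k\lambda$ give $k\lesssim\theta N$. Hence
\begin{equation}\label{eq:U0}
\|Th\|\ge\eta^{2\lambda}\|h\|\quad(h\in U_0),
\end{equation}
where $U_0\subset U$ has codimension $\lesssim\theta N$ in $U$. This proves (b).

Next let $Z\subset U^\perp$ have dimension $k\le N$, with $\|T_1h\|\ge2^{-\lambda/2}\|h\|$ on $Z$. Let $\Pi$ be the orthogonal projector onto $T_1Z$, and let $R:=(PT_2,\Pi)\colon\cH_{1/2}\to TU\times T_1Z$. Since $PT=0$ on $Z$, the restriction of $RT_1$ to $U\oplus Z$ is block triangular. The modulus of its determinant is therefore at least $V_N(T)e^{-kt_1\lambda/2}$. Fischer's inequality for $\det(RR^*)$ gives $V_{N+k}(R)\le V_N(T_2)$. Thus
\[
V_N(T)e^{-kt_1\lambda/2}\le V_N(T_2)V_{N+k}(T_1)\le\exp\big(-t_2\Theta_N-t_1\Theta_N-kt_1\lambda+C\theta tN\lambda\big).
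\]
With \eqref{eq:lower} this yields $k\lesssim\theta tN$, and in particular $k<N$. Consequently $\|T_1h\|\le2^{-\lambda/2}\|h\|$ on a subspace $U_1$ of $U^\perp$ of codimension $\lesssim\theta tN$.

For $h=h_0+h_1\in U_0\oplus U_1$ we have $Th_0\perp Th_1$. By \eqref{eq:U0},
\[
\|T_1h\|\lesssim\|h_0\|+2^{-\lambda/2}\|h_1\|\le\eta^{-2\lambda}\|Th\|+2^{-\lambda/2}\|h\|,
\]
which proves (a).
\end{proof}

\subsection{The effect of the random amplitude}
We use the following form of Cartan's estimate \cite[Lecture~11]{Le}. If $F$ is holomorphic near $\{|z|\le2eH\}$, with $F(0)=1$ and $|F|\le e^Q$, $Q>0$, then
\begin{equation}\label{eq:cartan}
\big|\{z\in[0,H]\colon\log|F(z)|<-sQ\}\big|\lesssim He^{-s}\quad(s>0).
\end{equation}

\begin{proposition}\label{prop:W}
There are $\vartheta\in(0,\frac18]$ and $\mu\ge1$ with the following property. Let $\eta\in(0,\vartheta/2]$, let $r>0$ be sufficiently small depending on $\eta$, and let $L\ge1$. On $\cE_H$, outside an event of probability at most $\exp(-r^{-\beta/4})$, for every ball $B(x,r)\subset\Omega$ the space of solutions in $B(x,r)$ contains
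\begin{enumerate}
\item[(a)] a subspace of codimension at most $r^{\beta/4}L^{n-1}$ on which
\[
|u|_{B(x,\vartheta r)}\le e^{-L}|u|_{B(x,r)}+\eta^{-\mu L}|u|_{B(x,\eta r)};
\]
\item[(b)] a subspace of dimension at least $L^{n-1}$ on which $|v|_{B(x,\eta r)}\ge\eta^{\mu L}|v|_{B(x,r)}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $\Gamma\ge1$ with $\Gamma^{-1}I\le a^{1/2}\le\Gamma I$ on $\cE_H$, and let $\vartheta:=1/(8\Gamma^2)$. Take a set of $\lesssim(\eta r)^{-n}$ points $x'\in\Omega$ such that each $x\in\Omega$ is within $\eta r/2$ of one of them. Let
\[
(\rho,\eta')\in\big\{(r/(2\Gamma),\eta),\ (2\Gamma r,\eta/(4\Gamma^2))\big\},
\]
and let $N:=\lceil C_0L^{n-1}\rceil$ for a large constant $C_0$.

Fix $x'$ and $(\rho,\eta')$. Put $M:=\sigma X(x')$ and $O:=X-X(x')$, and for $z\in\mathbb C$ and $y\in B_1$ let
\[
a_z(y):=e^{-M/2}\exp\big(M+zO(x'+\rho e^{M/2}y)\big)e^{-M/2}.
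\]
Then $a_0=I$, and $a_\sigma$ is the coefficient $a$ in the coordinates $y$. If $|M|\lesssim1$ and $O$ has $C^\beta$-seminorm at most $H$, then $\|a_z-I\|_{L_\infty}\le\eps:=Cr^\beta$ for $|z|\le6H$.

For fixed $M$ and $O$, let $F(z)$ be the determinant of the $N\times N$ matrix of $T_{\eta',1}$, for the coefficient $a_z$, in the first $N$ normalized solid harmonics. Let $t:=\log(1/\eta')$. The function $F$ is holomorphic, $F(0)=e^{-t\Theta_N}$, and by Lemma~\ref{lem:upper},
\[
|F(z)|\le V_N(T_{\eta',1})\le F(0)\exp(C\eps tN\lambda_N).
\]
By \eqref{eq:cartan}, inequality \eqref{eq:lower} with $\eta'$ and $\theta:=r^{\beta/2}$ holds for all $a_z$ with $z\in[0,H]$, outside a set of $z$ of measure $\lesssim\exp(-cr^{-\beta/2})$.

To turn this measure into a probability, take $\chi\in C_c^\infty(D)$ equal to one near $\overline\Omega$. Apply \eqref{eq:split} with the functions $c_0\chi E$, where $E$ runs through a basis of $\Sym$ and $c_0>0$ is small. Near $\overline\Omega$, the field $O$ is determined by $\widetilde X$. Given $\widetilde X$, the pair $(\sigma,M)$ has a density that is bounded where $\sigma\ge H^{-1}$ and $f_\sigma(\sigma)\le H$. On $\cE_H$ the matrix $M$ is bounded. By Fubini's theorem, the probability that $\cE_H$ holds and \eqref{eq:lower} fails for $a_\sigma$ is $\lesssim\exp(-cr^{-\beta/2})$. Summing over $x'$ and both pairs gives at most $\exp(-r^{-\beta/4})$ for small $r$.

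Outside this event Lemma~\ref{lem:codim} applies. Let $|x-x'|\le\eta r/2$ and $\mathcal O_s:=x'+\rho e^{M/2}B_s$. For both pairs, $\mathcal O_{\eta'}\subset B(x,\eta r)$. For the first pair, $B(x,\vartheta r)\subset\mathcal O_{1/2}$ and $\mathcal O_1\subset B(x,r)$, which gives (a). For the second pair, $B(x,r)\subset\mathcal O_1$, which gives (b). The multiplicative constants are absorbed by choosing first $C_0$ and then $\mu$ large, independently of $\eta$. The codimension is $\lesssim r^{\beta/2}\log(1/\eta)L^{n-1}$, which is as claimed for small $r$.
\end{proof}

\section{Overlap of two solutions}\label{sec:5}
Let $K\ge1$ and $\eta>0$ satisfy
\begin{equation}\label{eq:Keta}
K\eta\le\tfrac1{2000}.
\end{equation}
We say that $\cP(r,\Lambda)$ holds if, for every ball $B(x,r)\subset\Omega$ and \emph{every} solution $u$ in it,
\[
[u]_{B(x,r/4)}\le e^{-\Lambda}[u]_{B(x,r)}+e^{K\Lambda}[u]_{B(x,\eta r)}.
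\]
Given $r_0$ and $\Lambda_0$, we always write
\[
r_j:=(10\eta)^jr_0,\qquad\Lambda_j:=2^{-j}\Lambda_0.
\]

\begin{lemma}\label{lem:overlap}
For $\Lambda_*\ge2$ there are $c_*,r_*>0$, depending also on $K$, such that the following is true on $\cE_H$. Let $r_0\le r_*$, and suppose that $\cP(r_j,\Lambda_j)$ holds for all $j\ge0$ with $\Lambda_j\ge\Lambda_*$. Let $u$ and $v$ be solutions near the closure of $B(x_0,r_0)\subset\Omega$ such that, for $j=0$,
\begin{equation}\label{eq:state}
\begin{split}
|\nabla u(y)|&\le|\nabla u(x_j)|\exp\big(40K\Lambda_j|y-x_j|/r_j\big)\quad(y\in B(x_j,r_j)),\\
[v]_{B(x_j,r_j)}&\le e^{\Lambda_j/2}[v]_{B(x_j,r_j/4)}.
\end{split}
\end{equation}
Then
\[
\sup_{B(x_0,r_0)}|\nabla u|\,|\nabla v|\ge c_*e^{-8K\Lambda_0}|\nabla u(x_0)|\,[v]_{B(x_0,r_0)}.
\]
\end{lemma}

\begin{proof}
We may assume that the right-hand side is positive. Suppose that \eqref{eq:state} holds for some $j$ with $\Lambda_j\ge\Lambda_*$. We construct $x_{j+1}$ such that \eqref{eq:state} holds for $j+1$ with $u$ and $v$ interchanged.

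By $\cP(r_j,\Lambda_j)$ and $e^{-\Lambda_j/2}\le\frac12$,
\[
[v]_{B(x_j,\eta r_j)}\ge\tfrac12e^{-K\Lambda_j}[v]_{B(x_j,r_j/4)}\ge e^{-2K\Lambda_j}[v]_{B(x_j,r_j)}.
\]
Put $\tau:=2K\Lambda_j/(\eta r_j)=40K\Lambda_{j+1}/r_{j+1}$, and let $x_{j+1}$ maximize $|\nabla v(y)|e^{-\tau|y-x_j|}$ over $\overline{B(x_j,r_j)}$. The maximum is at least $e^{-4K\Lambda_j}[v]_{B(x_j,r_j)}$. Therefore
\[
|x_{j+1}-x_j|\le2\eta r_j,\qquad|\nabla v(x_{j+1})|\ge e^{-4K\Lambda_j}[v]_{B(x_j,r_j)}.
\]
By maximality, $|\nabla v(y)|\le|\nabla v(x_{j+1})|e^{\tau|y-x_{j+1}|}$, which is the first inequality of \eqref{eq:state} for $v$. Moreover, $x_j\in B(x_{j+1},r_{j+1}/4)$ and $B(x_{j+1},r_{j+1})\subset B(x_j,12\eta r_j)$. By \eqref{eq:Keta},
\[
[u]_{B(x_{j+1},r_{j+1})}\le e^{480K\eta\Lambda_j}|\nabla u(x_j)|\le e^{\Lambda_{j+1}/2}[u]_{B(x_{j+1},r_{j+1}/4)},
\]
which is the second inequality for $u$. Finally,
\[
|\nabla v(x_{j+1})|\,[u]_{B(x_{j+1},r_{j+1})}\ge e^{-4K\Lambda_j}|\nabla u(x_j)|\,[v]_{B(x_j,r_j)}.
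\]

We iterate until $\Lambda_j<\Lambda_*$, losing in total a factor of at most $e^{8K\Lambda_0}$. It remains to treat $\Lambda_0<\Lambda_*$. Rescale to $B_1$ and normalize so that $|\nabla u(0)|=[v]_{B_1}=1$. Then $[u]_{B_1}\le e^{40K\Lambda_*}$ and $[v]_{B_{1/4}}\ge e^{-\Lambda_*/2}$. If no $c_*$ and $r_*$ existed, there would be a sequence of such pairs with $r_0\to0$ and $\sup|\nabla u||\nabla v|\to0$. A subsequence converges in $C^1_{\rm loc}(B_1)$ to two nonconstant solutions of an elliptic equation with constant coefficients, for which $|\nabla u||\nabla v|\equiv0$. This contradicts their analyticity.
\end{proof}

\section{Removing the exceptional solutions}\label{sec:6}
We will chain three balls estimates by means of the following observation.

\begin{lemma}\label{lem:chain}
Let $L\ge1$, $K'\ge0$ and $L_j:=(K'+2)^{J-j}L$. If nonnegative numbers satisfy $d_j\le e^{-L_j}Q+e^{K'L_j}d_{j-1}$ for $0\le j\le J$, then
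\[
d_j\le2e^{-L}\big(Q+e^{(K'+2)^{J+1}L}d_{-1}\big)\quad(0\le j\le J).
\]
\end{lemma}

\begin{proof}
Let $Q'$ be the expression in brackets. Then $d_0\le e^{-L_0}Q'$. If $d_{j-1}\le2e^{-L_{j-1}}Q'$, then $d_j\le e^{-L_j}(1+2e^{-L_j})Q'\le2e^{-L_j}Q'$.
\end{proof}

\begin{theorem}[Three balls estimate]\label{thm:local}
There are $K$ and $\eta$ satisfying \eqref{eq:Keta}, and $\Lambda_*,r_*>0$, such that with $\gamma_0:=\beta/(10n)$,
\[
\PP\big(\cE_H\setminus\cP(r_0,\Lambda_0)\big)\le2\exp(-r_0^{-\gamma_0})\quad(r_0\le r_*,\ \Lambda_0\ge\Lambda_*).
\]
\end{theorem}

\begin{proof}
\emph{Step 1: parameters.} Let $\vartheta$ and $\mu$ be as in Proposition~\ref{prop:W}. Fix a finite set of points $\bar y$ with $\frac13\le|\bar y|\le\frac12$ such that every point of $\{0.35\le|y|\le0.45\}$ is within $\frac1{200}$ of one of them. For each $\bar y$ put
\[
S:=\{\tfrac1{20}<|y-\bar y|<\tfrac1{10}\}.
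\]
Choose points $y_0=0,y_1,\dots,y_J$ in the connected set $\{|y|\le\frac35,\ |y-\bar y|\ge\frac1{20}\}$ such that $|y_j-y_{j-1}|\le\vartheta/200$ and the balls $B(y_j,\vartheta/100)$ cover $S$. The number $J$ can be taken to depend on $n$ and $\vartheta$ only. Set
\[
C_1:=6+\kappa+3(n+\kappa)/\beta,\qquad K':=\mu\log(1/\eta),\qquad K:=2C_1(K'+2)^{J+1}.
\]
Since $K$ grows only like a power of $\log(1/\eta)$, we can fix $\eta\le\vartheta/2$ such that \eqref{eq:Keta} holds. Fix $i_0$ with $2^{i_0}\ge18K$, and put $\varrho:=(10\eta)^{i_0}\le\eta/20$. Below, $\Lambda_*$ is taken large, and then $r_*$ small.

For $i$ with $\Lambda_i\ge\Lambda_*$, let $\cG_i$ be the event that $\cE_H$ holds and that $\cP(r_j,\Lambda_j)$ holds for all $j>i$ with $\Lambda_j\ge\Lambda_*$. By considering the largest index at which $\cP$ fails, we see that it suffices to prove
\begin{equation}\label{eq:goal}
\PP\big(\cG_i\setminus\cP(r_i,\Lambda_i)\big)\le\exp(-r_i^{-\gamma_0}).
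\end{equation}
Fix $i$, and write
\[
r:=r_i,\qquad\Lambda:=\Lambda_i,\qquad\Lambda':=\Lambda_{i+i_0},\qquad L:=2C_1\Lambda,\qquad L':=\frac{\Lambda'}{4\mu\log(1/(2\varrho))}.
\]
Let $\cW\subset\cG_i$ be the event that, in addition, the following conclusions of Proposition~\ref{prop:W} hold:
\begin{itemize}
\item (a), with parameters $(r/100,\eta,L_j)$ for $L_j:=(K'+2)^{J-j}L$, $0\le j\le J$;
\item (b), with parameters $(r/8,2\varrho,L')$, provided that $L'\ge1$.
\end{itemize}
Then
\begin{equation}\label{eq:PW}
\PP(\cG_i\setminus\cW)\le(J+2)\exp(-r^{-\beta/4}).
\end{equation}

\emph{Step 2: a violating solution has a peak.} Take $\lesssim r^{-n}$ points $x'$ such that each point of $\Omega$ is within $\eta r/2$ of one of them. If $\cP(r,\Lambda)$ fails, then for one of these points, in the coordinates $y=(x-x')/r$, there is a solution $u$ in $B_{9/10}$ with
\begin{equation}\label{eq:bad}
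[u]_{B_{3/10}}\ge1,\qquad[u]_{B_{9/10}}\le e^\Lambda,\qquad[u]_{B_{\eta/2}}\le e^{-K\Lambda}.
\end{equation}
We work in these coordinates from now on. By the interior gradient estimate and the maximum principle,
\[
1\lesssim\operatorname{osc}_{B_{2/5}}u\lesssim\max_{|y|=2/5}|\nabla u(y)|.
\]
Let $x_0$ maximize $|\nabla u(y)|\exp(-40\Lambda\,||y|-\frac25|)$ over $\overline{B_{4/5}}$. The maximum is $\gtrsim1$, hence at least $e^{-\Lambda}$. Therefore $0.35\le|x_0|\le0.45$, and
\begin{equation}\label{eq:peak}
|\nabla u(x_0)|\gtrsim1,\qquad|\nabla u(y)|\le|\nabla u(x_0)|e^{40\Lambda|y-x_0|}\quad(y\in B_{4/5}).
\end{equation}
Fix $x'$ and $\bar y$. Call $u$ \emph{bad} if it satisfies \eqref{eq:bad}, and \eqref{eq:peak} for some $x_0$ with $|x_0-\bar y|\le\frac1{200}$. We estimate the probability that $\cW$ holds and a bad solution exists.

\emph{Step 3: there are few candidates.} Let $U:=B_{9/10}\setminus\overline{B(\bar y,1/40)}$. Let $\cV$ be the Hilbert space of solutions in $U$, with squared norm $|u|_U^2+e^{2K\Lambda}|u|_{B_{\eta/2}}^2$. It depends only on $a|_U$. Bad solutions have norm $\lesssim e^\Lambda$ in $\cV$.

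The balls $B(y_j,1/100)$ lie in $U$, and $B(y_j,\eta/100)\subset B(y_{j-1},\vartheta/100)$. On $\cW$, the estimates (a) for these $J+1$ balls hold simultaneously on a subspace of $\cV$ of codimension
\begin{equation}\label{eq:k}
k\lesssim r^{\beta/4}\Lambda^{n-1}.
\end{equation}
On this subspace, Lemma~\ref{lem:chain} with $d_j=|u|_{B(y_j,\vartheta/100)}$ gives $|u|_S\lesssim e^{-L}\|u\|_\cV$.

If $\Lambda\le r^{-\beta/(8n)}$, then $k=0$. A bad $u$ would then satisfy $|u|_S\lesssim e^{\Lambda-L}$. The Caccioppoli and Poincar\'e inequalities and the gradient estimate give $|\nabla u(x_0)|\lesssim|u|_S$, which contradicts \eqref{eq:peak} for large $\Lambda_*$. In this case \eqref{eq:goal} follows from \eqref{eq:PW}. So from now on
\begin{equation}\label{eq:large}
\Lambda>r^{-\beta/(8n)}.
\end{equation}
In particular $r\ge e^{-\Lambda}$, and $\Lambda$ exceeds any given constant if $r_*$ is small.

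The map $\cV\to L_2(S)^n\colon u\mapsto\nabla u$ has norm at most one, and it is within $Ce^{-L}$ of a map of rank at most $k$. Hence the ball of radius $Ce^\Lambda$ in $\cV$ can be divided into at most $(3e^L)^k$ \emph{cells}, such that any two members $u,u^*$ of one cell satisfy
\begin{equation}\label{eq:cell}
|u-u^*|_S\lesssim e^{\Lambda-L}.
\end{equation}
This division can be chosen in terms of $a|_U$ alone.

\emph{Step 4: a bad solution overlaps with many solutions.} Let $\cW$ hold and let $u$ be bad. By (b) there is a space $W$ of solutions in $B(x_0,1/8)$, of dimension
\begin{equation}\label{eq:m}
m\gtrsim\Lambda^{n-1},
\end{equation}
on which $|v|_{B(x_0,\varrho/4)}\ge e^{-\Lambda'/4}|v|_{B(x_0,1/8)}$. We equip $W$ with the norm $|\cdot|_{B(x_0,1/8)}$. For a unit vector $v\in W$ we have $[v]_{B(x_0,\varrho)}\lesssim1$ and $[v]_{B(x_0,\varrho/4)}\gtrsim e^{-\Lambda'/4}$.

Together with \eqref{eq:peak} and $\Lambda\le\Lambda'/\varrho$, this shows that $(u,v)$ satisfies \eqref{eq:state} on $B(x_0,\varrho)$ with growth parameter $\Lambda'$. In the original coordinates this ball has radius $r_{i+i_0}$. Since $\cG_i$ holds, Lemma~\ref{lem:overlap} applies. As $9K\Lambda'\le\Lambda/2$, we find that for each unit vector $v\in W$,
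\begin{equation}\label{eq:overlap}
|\nabla u(y^*)|\,|\nabla v(y^*)|\ge e^{-\Lambda}\quad\text{for some }y^*\in B(\bar y,1/100).
\end{equation}

\emph{Step 5: a tiny perturbation.} Put $h:=e^{-3\Lambda/\beta}$ and $b:=e^{-C_1\Lambda}$. Then
\[
b^2=e^{-L},\qquad b=e^{-(6+\kappa)\Lambda}h^{n+\kappa}.
\]
Fix $0\le\psi\in C_c^\infty(B_1)$, not identically zero. Let $(\psi_\nu)$ list the functions $\psi((y-y')/h)E$, where $y'\in2h\mathbb Z^n\cap B(\bar y,1/50)$ and $E$ runs through an orthonormal basis of $\Sym$. There are $\lesssim h^{-n}$ of them, and they vanish on $U$. In the original coordinates,
\[
\sum_\nu\|b\psi_\nu\|_{H^\kappa}^2\lesssim b^2h^{-n}(rh)^{-2\kappa}\le e^{-12\Lambda}.
\]
So by \eqref{eq:split} we may write $X=\widetilde X+b\sum_\nu\xi_\nu\psi_\nu$. Outside an event of probability at most $e^{-\Lambda}$, we have $\max_\nu|\xi_\nu|\le e^\Lambda$.

We condition on $(\sigma,\widetilde X)$. This fixes $a|_U$, and with it the space $\cV$. If $\cW$ holds for some value of $\xi$, then Step~3 provides one division into cells that serves for all $\xi$. Otherwise there is nothing to estimate.

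Fix a cell. Let $\Xi$ be the set of $\xi$ with $\max_\nu|\xi_\nu|\le e^\Lambda$ for which $\cW$ holds and some bad solution belongs to this cell. We claim that $\Xi$ has Gaussian measure at most $e^{-m\Lambda}$, with $m$ as in \eqref{eq:m}.

\emph{Step 6: proof of the claim.} Assume that $\Xi\neq\emptyset$, and fix $\xi^*\in\Xi$. Let $X^*$ and $a^*$ be the corresponding fields, let $u^*$ be a bad solution in the cell, and let $W$ be its space from Step~4. Consider any other $\xi\in\Xi$, with coefficient $a$ and bad solution $u$ in the cell. The difference $a-a^*$ is supported in $B(\bar y,1/40)$ and is $\lesssim be^\Lambda$.

Let $w:=u-u^*$, let $v\in W$ be a unit vector, and normalize both to have mean zero on $S$. By \eqref{eq:cell}, $\|w\|_{H^1(S)}\lesssim b^2e^\Lambda$, and $\|v\|_{H^1(S)}\lesssim1$. For $\varphi\in H^1_0(B(\bar y,1/10))$,
\begin{equation}\label{eq:w}
\int a^*\nabla w\cdot\nabla\varphi=-\int(a-a^*)\nabla u\cdot\nabla\varphi.
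\end{equation}
Let $\zeta\in C_c^\infty(B(\bar y,1/10))$ be a fixed cutoff function that equals one on $B(\bar y,1/20)$. Taking $\varphi=\zeta^2w$ gives $|w|_{B(\bar y,1/20)}\lesssim be^{2\Lambda}$. Now take $\varphi=\zeta v$, and subtract the equation of $v$ tested with $\zeta w$. This gives
\[
\Big|\int(a-a^*)\nabla u\cdot\nabla v\Big|=\Big|\int_Sa^*\nabla\zeta\cdot(v\nabla w-w\nabla v)\Big|\lesssim b^2e^\Lambda.
\]
On the left, replace $u$ by $u^*$, and replace $a-a^*$ by its linearization in $\xi-\xi^*$. Each replacement causes an error $\lesssim b^2e^{3\Lambda}$. After division by $b$ we obtain
\begin{equation}\label{eq:linear}
\Big|\sum_\nu(\xi_\nu-\xi_\nu^*)\,\mathcal J_\nu v\Big|\lesssim be^{3\Lambda},\qquad\mathcal J_\nu v:=\int\psi_\nu:\Psi_v\,dy.
\end{equation}
Here $\Psi_v:=\sigma\exp'(\sigma X^*)[\mathrm{sym}(\nabla u^*\otimes\nabla v)]$, and we used that the derivative $\exp'(M)$ of the matrix exponential is self-adjoint on $\Sym$. The linear map $\mathcal J$ does not depend on $\xi$.

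For $M$ in a bounded set, $\exp'(M)$ is uniformly positive definite. So \eqref{eq:overlap} gives $|\Psi_v(y^*)|\gtrsim e^{-\Lambda}$. On $B(\bar y,1/40)$ the $C^\beta$-norm of $\Psi_v$ is $\lesssim e^\Lambda$. Within distance $Ch$ of $y^*$, the function $\Psi_v$ therefore varies by $\lesssim h^\beta e^\Lambda=e^{-2\Lambda}$. Choosing the lattice point nearest to $y^*$ and a suitable $E$, we find a $\nu$ with $|\mathcal J_\nu v|\gtrsim h^ne^{-\Lambda}$.

This holds for every unit vector $v\in W$. Thus $\mathcal J$ has rank $m$, and all its singular values are $\gtrsim h^ne^{-\Lambda}$. By \eqref{eq:linear}, the orthogonal projection of $\xi-\xi^*$ onto the range of $\mathcal J$ has length at most
\[
Cbh^{-n}e^{4\Lambda}\le Ce^{-2\Lambda}\le e^{-\Lambda}.
\]
A standard normal vector in $\R^m$ lies in a given ball of radius $e^{-\Lambda}$ with probability at most $e^{-m\Lambda}$. The claim follows.

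\emph{Step 7: the union bound.} By \eqref{eq:k} and \eqref{eq:m}, $k\lesssim r^{\beta/4}m$. For small $r_*$, summing over the cells gives
\[
(3e^L)^ke^{-m\Lambda}\le e^{-m\Lambda/2}\le e^{-\Lambda/2}.
\]
Integrating over $(\sigma,\widetilde X)$, and summing over $x'$ and $\bar y$, we arrive at
\[
\PP\big(\cW\setminus\cP(r,\Lambda)\big)\lesssim r^{-n}e^{-\Lambda/2}.
\]
With \eqref{eq:PW} and \eqref{eq:large}, this proves \eqref{eq:goal}.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:7}
Fix smooth domains with $G\Subset G'\Subset\Omega'\Subset\Omega$, and a ball $\omega'\Subset\omega$. For small $r$, each point of $G'$ can be reached from the center of $\omega'$ in $J_r\lesssim1/r$ steps of length at most $r/8$ within $G'$. We take $r$ so small that the balls of radius $r$ around these points lie in $\Omega'$, the first one even in $\omega'$. Put $K_r:=(K+2)^{J_r+1}$ and $\Lambda:=|\log\delta|/K_r$.

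Suppose that $\Lambda\ge\Lambda_*$, that $\cE_H$ holds, and that $\cP(r,(K+2)^j\Lambda)$ holds for $0\le j\le J_r$. Let $w$ be as in the definition of $\Phi_a(\delta)$. Interior estimates give $[w]_{\Omega'}\lesssim1$ and $[w]_{\omega'}\lesssim\delta$. By Lemma~\ref{lem:chain},
\[
[w]_{G'}\le2e^{-\Lambda}\big([w]_{\Omega'}+e^{K_r\Lambda}[w]_{\omega'}\big)\lesssim e^{-\Lambda}.
\]
By Poincar\'e's inequality,
\[
\|w\|_{L_2(G)}\lesssim[w]_{G'}+\|w\|_{L_2(\omega)}\lesssim\delta^{1/K_r}.
\]
If $\Lambda<\Lambda_*$, the same bound follows from $\Phi_a\le1$. Hence Theorem~\ref{thm:local} gives a constant $C$, independent of $r$ and $\delta$, with
\begin{equation}\label{eq:final}
\PP\big(\cE_H\cap\{\Phi_a(\delta)>C\delta^{1/K_r}\}\big)\le2(J_r+1)\exp(-r^{-\gamma_0}).
\end{equation}

For (i), choose $H$ with $\PP(\cE_H)\ge1-p/2$. Then choose $r$ such that the right-hand side of \eqref{eq:final} is at most $p/2$, and take $\alpha=1/K_r$.

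For (ii), apply \eqref{eq:final} with $\delta_k:=\exp(-2^k)$ and $r=k^{-1/2}$. The probabilities are summable in $k$, and $K_r\le e^{C\sqrt k}$. By the Borel--Cantelli lemma, almost surely on $\cE_H$,
\[
\Phi_a(\delta_k)\le C\exp\big(-2^ke^{-C\sqrt k}\big)\quad\text{for all large }k.
\]
Since $\Phi_a$ is nondecreasing, this implies the asserted bound for every $\gamma<1$. Now let $H\to\infty$ through the integers. The modulus $\Phi_a$ can only increase when $\omega$ and $\Omega$ are shrunk and $G$ is enlarged. It therefore suffices to consider the countably many triples that consist of finite unions of rational balls. This proves (ii) for all domains simultaneously. Letting $\delta\to0$ gives the final assertion of the theorem. \qed

\section{Conclusion}\label{sec:8}
For anisotropic random coefficients of any positive H\"older regularity, the UC and Cauchy problems are almost surely uniquely determined by their data and conditionally stable. Regularized least squares approximations satisfy algebraic error bounds with high probability. The log-Lipschitz threshold is thus a feature of the worst case.

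Three questions are not settled here. First, we do not obtain a H\"older bound that holds almost surely at all noise levels at once, because the exceptional amplitudes in \eqref{eq:cartan} may depend on $N$. Second, apart from Corollary~\ref{cor:matern}, we do not exclude a null set of exceptional amplitudes. Third, purely scalar random coefficients do not satisfy Assumption~\ref{ass}, since Step~6 perturbs all entries of the matrix. We have also made no attempt to optimize the exponent $\alpha$.

\end{document}
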